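# Normal functions of bounded height on elliptic surfaces

Claude

*Autonomous unpublished manuscript*

## Contents

§0. Introduction

§1. Situation

§2. Associated lattice

§3. Main theorem

§4. Jet differentials

§5. Choice of the weight

§6. Differential equation

§7. Number of solutions

§8. Case of integral points

§9. Regulators

§10. Relationship with other works

§11. Remarks on what remains open

## §0. Introduction

Let $S$ be a compact Riemann surface of genus $g$ with function field $K$, and let
$$f:X\to S$$
be a relatively minimal elliptic surface with a zero section and at least one singular fiber. Put $\chi=\chi(\mathcal O_X)\ge1$, and let $E$ be the generic fiber.

Away from the singular fibers, $X$ is the intermediate Jacobian of the variation of Hodge structure $R^1f_*\mathbf Z(1)$ of weight $-1$. Its Néron model is the smooth locus of $f$. Its admissible normal functions are the points of $E(K)$ (cf. [Sai96]).

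Kato, Nakayama and Usui [KNU10] construct models of intermediate Jacobians over a disc to which admissible normal functions extend. Over a compact base these functions give Hodge classes, and a basic question is how many of them there can be. We study this question in the elliptic case.

Let $\langle\ ,\ \rangle$ be the height pairing on $E(K)$. Its natural unit is $\chi$. For example, integral points have height $O(\chi)$ when $g=0$. Put
$$N(H)=\#\{P\in E(K)\mid \langle P,P\rangle\le H\chi\}.$$
Hodge theory bounds the rank of $E(K)$ by $10\chi+2g-2$. For fixed $H$, sphere packing then gives
$$\log N(H)=O(g+\chi).\tag{0.1}$$

In this article we replace $\chi$ in (0.1) by its logarithm (§3):
$$\log N(H)\le e^{65\sqrt H}\,(g+\log 2\chi)\qquad(H\ge1).\tag{0.2}$$
Over a fixed base, the number of these normal functions is therefore polynomial in the degree of the discriminant. Nothing is assumed on the rank, the singular fibers or the $j$-invariant.

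Two applications follow. A minimal equation $y^2=x^3+a_4(t)x+a_6(t)$ has a number of polynomial solutions which is polynomial in its degree (§8). Mordell–Weil lattices of large rank have a regulator much larger than the lower bound for the height alone gives (§9).

The main step is to show that all points counted by $N(H)$ satisfy one algebraic differential equation whose order and degree depend only on $H$, provided $\chi$ is large compared with $g$ (§§4–6). The tool is the theory of jet differentials of Green and Griffiths. A solution of this equation is determined by a bounded number of initial values, and Bézout's theorem applies to those values (§7).

We treat only variations of rank two, and we do not obtain a bound independent of $\chi$ (§11).

## §1. Situation

We recall standard facts on elliptic surfaces ([Shi90], [SS19]). Points of $E(K)$ are identified with sections of $f$. Let $O$ be the zero section and $F$ a smooth fiber. Then
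$$K_X\equiv\kappa F,\quad \kappa=\chi+2g-2,\qquad c_2(X)=12\chi,\qquad h^{1,1}(X)=10\chi+2g,$$
and $P^2=-\chi$ for every section $P$. Put
$$\Theta=O+\chi F.$$
Then $\Theta^2=\chi$, $\Theta\cdot F=1$ and $\Theta\cdot P=P\cdot O+\chi$.

Shioda's formula for the height is
$$\langle P,P\rangle=2\,\Theta\cdot P-\sum_v\operatorname{contr}_v(P).$$
For a fiber of type $I_k,\ III,\ IV,\ I_k^*,\ IV^*,\ III^*$, the local term is at most $k/4,\ 1/2,\ 2/3,\ 1+k/4,\ 4/3,\ 3/2$, respectively. It is zero for the other types. In every case it is at most a quarter of the Euler number of the fiber. Hence
$$2\,\Theta\cdot P\le\langle P,P\rangle+3\chi.\tag{1.1}$$

The minimal Weierstrass model is
$$y^2=x^3+a_4x+a_6,\qquad a_i\in H^0(S,\mathcal L^i),\qquad\deg\mathcal L=\chi.$$
For $P\ne O$, let $Z_P=P^*O$, an effective divisor on $S$ of degree $P\cdot O$. Then
$$x(P)\in H^0(\mathcal L^2(2Z_P)),\qquad y(P)\in H^0(\mathcal L^3(3Z_P)).\tag{1.2}$$

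Fix a rational trivialization of $\mathcal L$, so that $a_4,a_6,x(P),y(P)$ become elements of $K$.Fix also a non-constant $t\in K$. For $z\in\overline K$, write $z^{(j)}=d^jz/dt^j$.

## §2. Associated lattice

For an integer $w\ge1$, put
$$\mathcal S_w=\{P\in E(K)\mid\Theta\cdot P\le w^2\chi\}.$$
We first record the classical packing bound, which we use when $g$ is large.

**Lemma 2.1.** $\#\mathcal S_w\le(1+2w)^{10\chi+2g}$. *In particular, $E(K)$ is countable.*

*Proof.* By the Hodge index theorem, minus the intersection form is a Euclidean metric on the orthogonal complement of $O$ and $F$ in $NS(X)_{\mathbf R}$. This space has dimension at most $10\chi+2g$. It contains the vectors
$$v_P=P-O-(\Theta\cdot P)F.$$
For $P\ne P'$ we have
$$\|v_P\|^2=2\,\Theta\cdot P,\qquad\|v_P-v_{P'}\|^2=2\chi+2P\cdot P'\ge2\chi.$$
So the open balls of radius $\frac12\sqrt{2\chi}$ about the $v_P$, for $P\in\mathcal S_w$, are disjoint. They lie in the ball of radius $(w+\frac12)\sqrt{2\chi}$ about the origin. Compare volumes. ∎

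## §3. Main theorem

**Theorem 3.1.** *For every integer $w\ge1$,*
$$\log\#\mathcal S_w\le e^{26w}(g+\log2\chi).$$
*Consequently, $(0.2)$ holds for every real $H\ge1$.*

The second assertion follows from the first. By (1.1), a point of height at most $H\chi$ lies in $\mathcal S_w$ for $w=\lceil\sqrt{2H}\,\rceil$, and this $w$ is at most $\frac52\sqrt H$.

From now on we fix $w$ and put
$$n=w\lceil e^{19w}\rceil,\qquad a=5n/w.\tag{3.1}$$
These are integers, and $e^{19w}\le n\le e^{20w}$. They do not depend on $X$.

The differential equation holds for algebraic points as well as rational ones. For $P\in E(\overline K)$, let $C_P\subset X$ be the closure of its image. Let $g_P$ be the geometric genus of $C_P$, and put $d_P=C_P\cdot F$.

**Theorem 3.2.** *Assume $\chi\ge4$. There is a non-zero polynomial $Q\in K[Y_0,\dots,Y_n]$ of total degree at most $2n^3$ with the following property. If $P=(x,y)\in E(\overline K)$ satisfies $y\ne0$ and*
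$$\Theta\cdot C_P\le w^2\chi\,d_P,\qquad 2g_P-2\le\frac{\chi}{5n}\,d_P,\tag{3.2}$$
*then $Q(x,x^{(1)},\dots,x^{(n)})=0$.*

Theorem 3.2 is proved in §6, and Theorem 3.1 in §7.

## §4. Jet differentials

**4.1.** We review the bundles of Green and Griffiths ([GG80] §1, [Dem97] §6). For a smooth variety $V$, let $\mathcal J_{n,m}(V)$ be the sheaf of jet differentials of order $n$ and weight $m$.

In étale coordinates $(z_i)$, its sections are the polynomials in the symbols $d^jz_i$ ($1\le j\le n$), with regular coefficients, which are homogeneous of weight $m$. Here $d^jz_i$ has weight $j$. Such a section is evaluated on a germ $(\mathbf C,0)\to V$ by substituting the $j$-th derivative of $z_i$ for $d^jz_i$.

The sheaf $\mathcal J_{n,m}(V)$ is locally free, and jet differentials pull back under morphisms. There is a filtration on it whose graded pieces are
$$\mathcal G_{\mathbf l}=\bigotimes_{j=1}^n\operatorname{Sym}^{l_j}\Omega^1_V,\qquad \mathbf l=(l_1,\dots,l_n)\in\mathbf Z_{\ge0}^n,\quad\sum_j jl_j=m.$$

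We use the notation
$$|\mathbf l|=\sum l_j,\qquad m(\mathbf l)=\sum jl_j,\qquad q(\mathbf l)=\sum l_j(l_j+2),\qquad\rho(\mathbf l)=\prod(l_j+1).$$
For $V=X$, the bundle $\mathcal G_{\mathbf l}$ has rank $\rho(\mathbf l)$.

**Lemma 4.2.** *Let $b\in\mathbf Z$ and $M=\mathcal O_X(a\Theta-bF)$. Then $H^2(X,\mathcal G_{\mathbf l}\otimes M)=0$, and*
$$\frac{\chi(X,\mathcal G_{\mathbf l}\otimes M)}{\rho(\mathbf l)}=\frac{a^2\chi}2-ab+\frac{a(|\mathbf l|-1)\kappa}2-2\chi\,q(\mathbf l)+\chi.\tag{4.1}$$

*Proof.* On any smooth fiber, $\Omega^1_X$ is an extension of the trivial line bundle by itself. So on that fiber, $\mathcal G_{\mathbf l}^\vee\otimes K_X\otimes M^{-1}$ is an iterated extension of line bundles of degree $-a<0$. It therefore has no non-zero section. Serre duality gives the vanishing of $H^2$.

Let $\alpha,\beta$ be the Chern roots of $\Omega^1_X$. Then $\alpha+\beta=K_X$, and
$$(\alpha-\beta)^2=K_X^2-4c_2(X)=-48\chi.$$
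The Chern roots of $\mathcal G_{\mathbf l}\otimes M$ are
$$\gamma=M+\tfrac12|\mathbf l|K_X+(s_1+\dots+s_n)(\alpha-\beta),$$
where $s_j$ runs through $-l_j/2,\ -l_j/2+1,\ \dots,\ l_j/2$. The sum $\sum s_j$ has mean $0$ and mean square $q(\mathbf l)/12$.

By Riemann–Roch, the left side of (4.1) is the mean of $\frac12\gamma(\gamma-K_X)+\chi$. This mean equals
$$\tfrac12\left(M+\tfrac12|\mathbf l|K_X\right)\cdot\left(M+\tfrac12(|\mathbf l|-2)K_X\right)-2\chi\,q(\mathbf l)+\chi.$$
Substitute $\Theta^2=\chi$, $\Theta\cdot F=1$ and $F^2=0$. ∎

For the values of $b$ that we need, every term of (4.1) has size proportional to $\chi$, up to negligible terms. This is the reason why the order and the weight can be chosen independently of $X$.

## §5. Choice of the weight

For $m\ge1$, put
$$b_m=\left\lfloor aw^2\chi+\frac{m\chi}{a}\right\rfloor+1,\qquad M_m=\mathcal O_X(a\Theta-b_mF).$$

**Proposition 5.1.** *Assume $\chi\ge4$. Then*
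$$H^0(X,\mathcal J_{n,m}(X)\otimes M_m)\ne0$$
*for some $m$ with $1\le m\le n^3/5$.*

*Proof.* Define
$$\Phi(\mathbf l)=\frac{a|\mathbf l|}4-25n^2-2q(\mathbf l)-m(\mathbf l).$$
We have $\kappa\ge\chi/2$, and $ab_m\le25n^2\chi+m\chi+a$ because $a^2w^2=25n^2$. So for $m(\mathbf l)=m\ge1$, the right side of (4.1) with $b=b_m$ is at least
$$\chi\left(\Phi(\mathbf l)+\frac{a^2}2-\frac a4-\frac a\chi\right)\ge\chi\,\Phi(\mathbf l).$$
By Lemma 4.2 and the filtration in 4.1,
$$h^0(X,\mathcal J_{n,m}(X)\otimes M_m)\ge\chi\sum_{m(\mathbf l)=m}\rho(\mathbf l)\,\Phi(\mathbf l).\tag{5.1}$$

We average over all weights at once. Give $\mathbf Z_{\ge0}^n$ the probability distribution proportional to $\rho(\mathbf l)e^{-m(\mathbf l)/n}$. The coordinates $l_j$ are independent, and $l_j$ has distribution proportional to $(l+1)\xi_j^{\,l}$ with $\xi_j=e^{-j/n}$.

For $0<\xi<1$ we have
$$\sum_l(l+1)\xi^l=\frac1{(1-\xi)^2},\qquad\sum_l l(l+1)\xi^l=\frac{2\xi}{(1-\xi)^3},\qquad\sum_l l(l+1)(l+2)\xi^l=\frac{6\xi}{(1-\xi)^4}.$$
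Hence the expectations satisfy
$$\frac{2n}j-1\le\mathbf E\,l_j=\frac2{e^{j/n}-1}\le\frac{2n}j,\qquad
\mathbf E\,l_j(l_j+2)=\frac6{(2\sinh(j/2n))^2}\le\frac{6n^2}{j^2}.$$
Sum over $j$, using $\sum_{j\le n}1/j\ge\log n+\frac12$. This gives
$$\mathbf E|\mathbf l|\ge2n\log n\ge38nw,\qquad\mathbf E\,q(\mathbf l)\le\pi^2n^2<10n^2,\qquad\mathbf E\,m(\mathbf l)\le2n^2.$$
Therefore
$$\mathbf E\,\Phi\ge\left(\tfrac54\cdot38-25-20-2\right)n^2=\tfrac12n^2>0.$$

So the sum in (5.1) is positive for some $m$. This $m$ is not $0$, since $\Phi(\mathbf 0)<0$. Some $\mathbf l$ of weight $m$ has $\Phi(\mathbf l)>0$, and therefore
$$m<\sum_{j=1}^n\left(\frac{al_j}4-2l_j^2\right)\le\frac{na^2}{128}\le\frac{n^3}5.\qquad∎$$

## §6. Differential equation

We prove Theorem 3.2. Fix $m$ as in Proposition 5.1, and a non-zero section $\sigma$ of $\mathcal J_{n,m}(X)\otimes M_m$.

**6.1.** Let $P$ satisfy (3.2), and let $\nu:C\to X$ be the normalization of $C_P$. We show that $\nu^*\sigma=0$.

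The bundle $\mathcal J_{n,m}(C)\otimes\nu^*M_m$ is an iterated extension of line bundles $K_C^{\,l}\otimes\nu^*M_m$ with $1\le l\le m$. Since $a\le5n$, each of them has degree at most
$$d_P\left(\frac{m\chi}a+aw^2\chi-b_m\right)<0.$$
So $\nu^*\sigma=0$. That is, $\sigma$ vanishes on every germ which factors through $C$, however it is parametrized.

**6.2.** Next we write $\sigma$ in coordinates on the generic fiber. There $M_m=\mathcal O(aO)$. Outside the points of order dividing $2$, the functions $(t,x)$ are étale coordinates. Hence $\sigma$ is a non-zero polynomial of weight $m$ in the symbols $d^jt,\ d^jx$, with coefficients $c\in K[x,y,y^{-1}]$.

We bound the poles of these coefficients. Let $\partial_t,\partial_x$ be the partial derivatives for the coordinates $(t,x)$.

Near $y=0$, the functions $(t,y)$ are étale coordinates, and $\sigma$ is regular in them. By the chain rule, $d^jy$ is a polynomial in the symbols of $t$ and $x$. Its coefficients are constant multiples of the derivatives $\partial_t^{\,i}\partial_x^{\,k}y$ with $1\le i+k\le j$. These have poles of order at most $2j-1$ along $y=0$. So each $c$ has poles of order at most $2m$ along $y=0$.

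Near $O$, the functions $(t,z)$ with $z=x/y$ are étale coordinates. The functions
$$\partial_xz=\frac1y-\frac{x(3x^2+a_4)}{2y^3},\qquad\partial_tz=-\frac{x\,(a_4^{(1)}x+a_6^{(1)})}{2y^3}$$
are regular at $O$. Thus $\partial_t$ and $\partial_x$ preserve the local ring at $O$. So each $c$ has a pole of order at most $a$ there.

It follows that $y^{2m}c$ lies in $K[x,y]$ and has a pole of order at most $a+6m$ at $O$.

**6.3.** Choose constants $\lambda_1,\dots,\lambda_n\in\mathbf C$, with $\lambda_1\ne0$, such that $\sigma$ remains non-zero after the substitution $d^jt=\lambda_j$. A general choice has this property.

At a general point of $C$, choose a parameter so that $t$ has these derivatives. By the chain rule, the values of $dx,\dots,d^nx$ are obtained from $x^{(1)},\dots,x^{(n)}$ by a triangular linear substitution. This substitution is invertible and depends only on the $\lambda_j$.

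Make these substitutions in $y^{2m}\sigma$. We obtain a non-zero polynomial
$$\widetilde Q\in K[x,y][Y_1,\dots,Y_n]$$
of degree at most $m$ in the $Y_j$. Its coefficients have poles of order at most $a+6m$ at $O$. By 6.1, it vanishes on $(x,y,x^{(1)},\dots,x^{(n)})$ for every $P$ as in Theorem 3.2.

Let $Q$ be the product of $\widetilde Q$ and its image under $y\mapsto-y$, and write $Y_0$ for $x$. Then $Q$ is a non-zero element of $K[Y_0,\dots,Y_n]$. It has degree at most $a+6m$ in $Y_0$, and total degree at most $2m$ in the other variables. Finally,
$$a+8m\le5n+\tfrac85n^3\le2n^3.$$
This proves Theorem 3.2. ∎

## §7. Number of solutions

Put
$$D=2n^3,\qquad T=3w^2\chi+3\chi+g,\qquad\mu=3T+n+1,\qquad\Delta=12D\mu(T+1).$$
For $R\in K[Y_0,\dots,Y_n]$ and $P=(x,y)\in E(K)$, write $R(P)=R(x,x^{(1)},\dots,x^{(n)})$. Write $R_i=\partial R/\partial Y_i$.

**Proposition 7.1.** *Let $0\le j\le n$, and let $R\in K[Y_0,\dots,Y_j]$ have total degree at most $D$. Then at most $\Delta^{j+2}$ points $P\in\mathcal S_w\setminus\{O\}$ satisfy*
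$$y(P)\ne0,\qquad R(P)=0,\qquad R_j(P)\ne0.$$

*Proof.* Let $\mathcal T$ be the set of these points. It is finite by Lemma 2.1, and we may assume that it is not empty. Fix a line bundle $\mathcal A$ on $S$ of degree $3w^2\chi+g$, with a rational trivialization.

Choose $s\in S$ general, so that the following hold.

- The trivializations of $\mathcal A$ and $\mathcal L$ are valid at $s$, and $t-t(s)$ is a local parameter there.
- The coefficients of $R$ are regular at $s$.
- For every $P\in\mathcal T$, the functions $x(P)$ and $y(P)$ are regular at $s$, and $y(P)R_j(P)$ does not vanish at $s$.

Replace $t$ by $t-t(s)$. The local ring $\mathcal O=\mathcal O_{S,s}$ is stable under $d/dt$.

*Step 1: formal solutions.* Let $W$ be a further variable, and put
$$U=WR_j,\qquad\mathcal B=\mathcal O[Y_0,\dots,Y_j,W][U^{-1}].$$
Let $R^t$ be obtained from $R$ by differentiating its coefficients. Extend $d/dt$ to a derivation $\delta$ of $\mathcal B$ by
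$$\delta Y_i=Y_{i+1}\quad(i<j),\qquad
\delta Y_j=-\frac{R^t+\sum_{i<j}R_iY_{i+1}}{R_j},\qquad
\delta W=\frac{\delta(Y_0^3+a_4Y_0+a_6)}{2W}.$$
Then $\delta$ kills $G=W^2-Y_0^3-a_4Y_0-a_6$.

Let $p\in\mathbf C^{j+2}$ satisfy $U(s,p)\ne0$. The map
$$\tau_p:\mathcal B\to\mathbf C[[t]],\qquad\varphi\mapsto\sum_{k\ge0}(\delta^k\varphi)(s,p)\,\frac{t^k}{k!}$$
is a homomorphism of differential rings, and it extends the Taylor expansion on $\mathcal O$. Put $x_p=\tau_p(Y_0)$ and $y_p=\tau_p(W)$. Then
$$p=\bigl(x_p(0),\,x_p^{(1)}(0),\,\dots,\,x_p^{(j)}(0),\,y_p(0)\bigr).\tag{7.1}$$
If $G(s,p)=0$, then $(x_p,y_p)$ satisfies the Weierstrass equation.

For $P\in\mathcal T$, evaluation at $(x,x^{(1)},\dots,x^{(j)},y)$ is a homomorphism of differential rings $\mathcal B\to\mathcal O$. Let $p(P)$ be the value of this tuple at $s$. Then $x_{p(P)}$ and $y_{p(P)}$ are the Taylor series of $x(P)$ and $y(P)$. In particular, $P\mapsto p(P)$ is injective.

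*Step 2: degrees.* We have $\deg U\le D$. The derivation $U\delta$ preserves the polynomial ring and raises degrees by at most $D+1$. For a polynomial $\varphi$,
$$\delta\left(\frac{\varphi}{U^{2k}}\right)=\frac{U\cdot U\delta\varphi-2k\,\varphi\cdot U\delta U}{U^{2k+2}}.$$
By induction, $U^{2k}\delta^kY_0$ and $U^{2k}\delta^kW$ are polynomials of degree at most $1+3Dk$.

Consequently, after multiplication by $U(s,p)^{2\mu}$, the first $\mu$ coefficients of $x_p$ and $y_p$ are polynomials in $p$ of degree at most $4D\mu$.

*Step 3: equations for the initial values.* Let $\mathcal Y$ be the set of $p$ with $U(s,p)\ne0$ and $G(s,p)=0$ for which there is a non-zero triple
$$(u_0,u_1,u_2)\in H^0(\mathcal A)\oplus H^0(\mathcal A\otimes\mathcal L^2)\oplus H^0(\mathcal A\otimes\mathcal L^3)$$
satisfying
$$u_0x_p\equiv u_1,\qquad u_0y_p\equiv u_2\pmod{t^\mu}.\tag{7.2}$$

Each of the three line bundles has degree at most $T$. So (7.2) is a system of $2\mu$ linear equations in at most $3(T+1)$ unknowns. It has a non-zero solution exactly when its maximal minors vanish. By Step 2, $\mathcal Y$ is defined, inside the open set $U(s,p)\ne0$, by polynomials of degree at most $\Delta$.

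If $P\in\mathcal T$, then $p(P)\in\mathcal Y$. Indeed, $\deg Z_P\le w^2\chi$, so $\mathcal A(-3Z_P)$ has degree at least $g$ and has a non-zero section $u_0$. By (1.2), we may take $u_1=u_0x(P)$ and $u_2=u_0y(P)$.

*Step 4: $\mathcal Y$ is finite.* Let $p\in\mathcal Y$, and let $(u_0,u_1,u_2)$ be as in (7.2). If $u_0=0$, then $u_1$ and $u_2$ vanish at $s$ to order at least $\mu>T$, and so they are zero. Hence $u_0\ne0$.

The section
$$u_0u_2^2-u_1^3-a_4u_1u_0^2-a_6u_0^3\in H^0(\mathcal A^3\otimes\mathcal L^6)$$
vanishes at $s$ to order at least $\mu$. The degree of its line bundle is at most $3T<\mu$, so the section is zero. Thus $(u_1/u_0,\,u_2/u_0)$ is a point of $E(K)$.

Since $u_0$ vanishes at $s$ to order at most $T$, this point agrees with $(x_p,y_p)$ modulo $t^{\mu-T}$. We have $\mu-T>n$, so it determines $p$ by (7.1). As $E(K)$ is countable, so is $\mathcal Y$. A countable quasi-affine set over $\mathbf C$ is finite.

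The points of $\mathcal Y$ are therefore isolated zeros of a family of polynomials of degree at most $\Delta$ in $j+2$ variables. By Bézout's theorem there are at most $\Delta^{j+2}$ of them (take $j+2$ general linear combinations, and use [Ful84] 12.3). ∎

**7.2.** *Proof of Theorem 3.1.* If $\chi<4$, Lemma 2.1 gives
$$\log\#\mathcal S_w\le2w(30+2g).$$
If $2g-2>\chi/(5n)$, then $\chi<10ng$, and Lemma 2.1 gives
$$\log\#\mathcal S_w\le2w(100n+2)g\le e^{26w}g.$$
The theorem holds in both cases.

Assume now that $\chi\ge4$ and $2g-2\le\chi/(5n)$. Every $P\in\mathcal S_w$ satisfies (3.2), with $d_P=1$ and $g_P=g$. Let $Q$ be as in Theorem 3.2.

Put $Q^{[0]}=Q$. As long as $Q^{[i]}$ involves some variable, let $Q^{[i+1]}$ be its partial derivative with respect to the variable of highest index that occurs in it. After at most $D$ steps, this sequence ends with a non-zero element of $K$.

Let $P\in\mathcal S_w$ be of order not dividing $2$. Since $Q(P)=0$, there is a last $i$ with $Q^{[i]}(P)=0$. Then $P$ satisfies the conditions of Proposition 7.1 for $R=Q^{[i]}$. Hence
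$$\#\mathcal S_w\le4+D\Delta^{n+2}.$$

Here $g\le\chi$. So $T\le7w^2\chi$, $\mu\le n\chi$, and
$$\Delta\le192w^2n^4\chi^2\le n^5\chi^2.$$
Therefore $\#\mathcal S_w\le(n^5\chi^2)^{n+3}$. Using $n\le e^{20w}$ and $\log2\chi\ge2$, we obtain
$$\log\#\mathcal S_w\le(n+3)(100w+2\log\chi)\le104\,w\,e^{20w}\log2\chi\le e^{26w}\log2\chi.\qquad∎$$

## §8. Case of integral points

Let $k$ be a field of characteristic $0$. Let $a_4,a_6\in k[t_1,\dots,t_\ell]$ be polynomials, not both constant, with $4a_4^3+27a_6^2\ne0$. Call the pair *minimal* if there is no non-constant polynomial $u$ with $u^4\mid a_4$ and $u^6\mid a_6$. Let $d$ be the least integer with $\deg a_4\le4d$ and $\deg a_6\le6d$.

**Corollary 8.1.** *There is an absolute constant $c$ such that, for every minimal pair, the equation*
$$y^2=x^3+a_4x+a_6$$
*has at most $(2d)^c$ solutions with $x,y\in k[t_1,\dots,t_\ell]$. One may take $c=e^{156}$.*

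For example, $y^2=x^3+h(t)$ has a number of polynomial solutions which is polynomial in $\deg h$, for $h$ non-constant and free of sixth powers.

*Proof.* It suffices to bound each finite set of solutions, so we may assume $k=\mathbf C$. Restriction to a general line keeps these solutions distinct. It also preserves $d$ and minimality, because the line meets the reduced zero divisors of the non-zero coefficients transversally. So we may assume $\ell=1$. Then $g=0$ and $\chi=d$.

We claim that every solution has $\deg x\le56d$. This is Siegel's classical argument (cf. [Mas84]).

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the roots of the cubic. They are integral over $\mathbf C[t]$ and have poles of order at most $2d$ at infinity. So the claim holds if $y=0$. Assume $y\ne0$.

Let $\Sigma$ consist of $\infty$ and the zeros of the discriminant, so that $\#\Sigma\le12d+1$. Choose $\xi_i$ with $\xi_i^2=x-\epsilon_i$, and let $L$ be generated over $K$ by the $\epsilon_i$ and the $\xi_i$. Outside $\Sigma$, at most one of the $x-\epsilon_i$ vanishes at any place, and it vanishes to even order. Hence $L/K$ is unramified outside $\Sigma$.

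For $i\ne j$, the elements $\xi_i\pm\xi_j$ are units outside $\Sigma$, since they are integral and their product is $\epsilon_j-\epsilon_i$. Put
$$u_\pm=\frac{\xi_1\pm\xi_3}{\xi_1-\xi_2}.$$
Then $u_\pm$ and $1-u_\pm$ are units outside $\Sigma$.

Write $\operatorname{ht}(u)=\deg_L(u)/[L:K]$. If $u$ is non-constant and $u,\ 1-u$ are units outside $\Sigma$, the Mason–Stothers inequality and the Hurwitz formula give $\operatorname{ht}(u)\le\#\Sigma-2$. So $\operatorname{ht}(u_\pm)\le\#\Sigma$ in all cases. Now
$$x=\epsilon_1+(\epsilon_3-\epsilon_1)\frac{(u_++u_-)^2}{4u_+u_-},$$
and the fraction is a rational function of degree $2$ in $u_+/u_-$. Hence
$$\deg x\le4d+4\,\#\Sigma\le56d.$$

A polynomial solution $P$ meets $O$ only at infinity, with multiplicity $\frac12\max(0,\deg x-2d)\le27d$. Thus $\Theta\cdot P\le28d$, and $P\in\mathcal S_6$. Apply Theorem 3.1. ∎

## §9. Regulators

Let $r\ge1$ be the rank of $E(K)$. Let $\operatorname{Reg}$ be the determinant of the height pairing on $E(K)/(\text{torsion})$.

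A lower bound of size $\chi$ for the height of non-torsion points gives, by Minkowski's theorem, $\operatorname{Reg}^{1/r}\gg\chi/r$. The explicit dependence on $H$ in (0.2) improves this by an unbounded factor.

**Corollary 9.1.** *Put*
$$\lambda=\log\frac r{g+\log2\chi}.$$
*If $\lambda\ge65$, then*
$$\operatorname{Reg}^{1/r}\ge\left(\frac{\lambda}{65e}\right)^2\frac\chi r.$$

*Proof.* Take $H=(\lambda/65)^2$. Then (0.2) gives $N(H)\le e^r$.

A cube of side $\sqrt{H\chi/r}$ in $E(K)\otimes\mathbf R$ has diameter $\sqrt{H\chi}$. By averaging over its translates, some translate contains at least $(H\chi/r)^{r/2}\operatorname{Reg}^{-1/2}$ lattice points. Subtracting one of these points from all of them gives
$$(H\chi/r)^{r/2}\operatorname{Reg}^{-1/2}\le N(H)\le e^r.\qquad∎$$

For instance, take $g=0$ and fix $\varepsilon>0$. If $\chi$ is large and $r\ge\chi^\varepsilon$, then
$$\operatorname{Reg}^{1/r}\gg_\varepsilon(\log\chi)^2\,\chi/r.$$
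In particular, a sequence of elliptic surfaces over $\mathbf P^1$ with $\chi\to\infty$ cannot have both rank proportional to $\chi$ and regulator $e^{O(\chi)}$.

## §10. Relationship with other works

Hindry and Silverman [HS88] proved Lang's lower bound for the height on elliptic curves over function fields of characteristic $0$. They deduced a bound for integral points which is exponential in the rank. Sedunova [Sed17] treats finite constant fields. Gillibert, Hallouin and Levin [GHL25] count points of bounded height using descent. To our knowledge, the earlier general bounds over $\mathbf C(t)$ are exponential in the rank or in the degree, and no general bound $o(\chi)$ for the rank is known.

Looper and Yap [LY26] proved uniform boundedness of torsion and the Lang–Silverman conjecture for abelian varieties over function fields of characteristic $0$. Gao and Gu [GaGu26] gave another proof. Those results concern heights below a small multiple of the Faltings height. Theorem 3.1 applies to every multiple, but only in dimension one.

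The use of differentials to constrain curves of small genus goes back to Bogomolov [Bog77]. The higher order version is due to Green and Griffiths [GG80], who observed the gain from the harmonic series that appears in §5. Demailly [Dem11] gave it a probabilistic form. These works concern varieties of general type. Here $K_X^2=0$, and the additions are the twist by $a\Theta$, the bounds on order and weight independent of $X$, and the counting consequences. Buium [Bui93] used jet spaces and Bézout's theorem to count points on curves, with a bound depending on the rank.

The general plan is to find a differential equation of bounded order and then count its solutions through their initial values. It parallels recent work on list decoding of Reed–Solomon codes; see [Jer26], [HKS26] and the works cited there. The reduction to a non-vanishing partial derivative in 7.2, and the power series method in Steps 1 and 2 of Proposition 7.1, are used in that subject (cf. [Kop15]).

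## §11. Remarks on what remains open

**11.1.** One may expect $N(H)$ to be bounded in terms of $H$ and $g$ alone. This would follow from boundedness of ranks, which is open. We do not prove it. Our differential equation already has bounded order and degree. The dependence on $\chi$ enters only through the number $\mu$ of Taylor coefficients and the number of unknowns in (7.2).

**11.2.** We do not treat intermediate Jacobians of higher rank. For an abelian scheme of higher dimension, one differential equation no longer leaves a finite-dimensional space of formal solutions. For non-algebraic intermediate Jacobians, such as the example with a slit in [KNU10] §9, there is no projective model on which to carry out §4.

## References

[Bog77] F. Bogomolov, *Families of curves on a surface of general type*, Dokl. Akad. Nauk SSSR 236 (1977).

[Bui93] A. Buium, *Effective bound for the geometric Lang conjecture*, Duke Math. J. 71 (1993).

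[Dem97] J.-P. Demailly, *Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[Dem11] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[Ful84] W. Fulton, *Intersection theory*, Springer, 1984.

[GaGu26] Z. Gao and K. Gu, *Uniformity in rational torsion and small points on abelian varieties*, arXiv:2608.22285.

[GG80] M. Green and P. Griffiths, *Two applications of algebraic geometry to entire holomorphic mappings*, The Chern Symposium 1979, Springer, 1980.

[GHL25] J. Gillibert, E. Hallouin and A. Levin, *Counting rational points on elliptic and hyperelliptic curves over function fields*, arXiv:2510.13292.

[HKS26] P. Harsha, M. Kumar and R. Saptharishi, *Reed–Solomon codes at capacity: algorithmic list-decoding and proximity gaps*, arXiv:2610.08610.

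[HS88] M. Hindry and J. Silverman, *The canonical height and integral points on elliptic curves*, Invent. Math. 93 (1988).

[Jer26] F. G. Jeronimo, *Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes*, arXiv:2609.05870.

[KNU10] K. Kato, C. Nakayama and S. Usui, *Log intermediate Jacobians*, Proc. Japan Acad. Ser. A 86 (2010). Section numbers refer to the arXiv version of 2009.

[Kop15] S. Kopparty, *List-decoding multiplicity codes*, Theory Comput. 11 (2015).

[LY26] N. Looper and J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[Mas84] R. C. Mason, *Diophantine equations over function fields*, Cambridge University Press, 1984.

[Sai96] M. Saito, *Admissible normal functions*, J. Algebraic Geom. 5 (1996).

[Sed17] A. Sedunova, *Bounds for the integral points on elliptic curves over function fields*, arXiv:1710.00430.

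[Shi90] T. Shioda, *On the Mordell–Weil lattices*, Comment. Math. Univ. St. Pauli 39 (1990).

[SS19] M. Schütt and T. Shioda, *Mordell–Weil lattices*, Springer, 2019.
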